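# The mirror P=W identity for dual fans

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clarke showed that the classical toric mirror constructions come from dual fans. Harder and Lee proved that the two Landau–Ginzburg models of a convex dual pair have mirror irregular Hodge numbers. We refine this from two gradings to four: on graded dimensions, duality of fans also exchanges the weight filtration and the perverse Leray filtration. We prove a version for non-convex fans as well. As an application, we prove the mirror P=W identity conjectured by Katzarkov, Przyjalkowski and Harder for the log Calabi–Yau complete intersections of all dual nef-partitions.

## 1. Introduction

Let $N,M$ be dual lattices of rank $d$. A *stacky fan* $\Sigma$ in $N$ is a finite simplicial fan with a nonzero lattice vector $v_\rho$ on each ray. It defines a smooth toric Deligne–Mumford stack $\mathcal X_\Sigma$ over $\mathbb C$, with coarse space $X_\Sigma$.

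Let $\deg$ be the conewise linear function with $\deg v_\rho=1$, and put $\Delta_\Sigma=\{\deg\le1\}$. We call $\Sigma$ *convex* if $\Delta_\Sigma$ is convex. This is stronger than having convex support. Stacky fans $\Sigma$ in $N$ and $\check\Sigma$ in $M$ are *dual* if $\langle|\check\Sigma|,|\Sigma|\rangle\ge0$.

The *Newton polytope* of $w=\sum c_m\chi^m$ is the convex hull of $0$ and the exponents of $w$. We call $w$ *nondegenerate* if, for every face $F\not\ni0$, the truncation $w_F$ and its differential $dw_F$ have no common zero on the torus. Generic coefficients have this property.

### Previous results

Clarke [Cl] proved that the constructions of Greene–Plesser, Berglund–Hübsch, Batyrev–Borisov, Givental and Hori–Vafa come from dual fans, with the rays of each fan giving the potential on the other side. He asked which mirror comparisons hold for general dual fans. The best answers I know are these.

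* Harder and Lee [HL] proved that convex quasi-projective dual stacky fans, with generic potentials, have mirror orbifold irregular Hodge numbers. This recovers the theorem of Batyrev–Borisov [BB]. It fails without convexity. They treat some non-convex cases by passing to root stacks.
* Wang [W1] extended this equality to non-simplicial fans and all nondegenerate potentials. When one fan is complete and the other is $\{0\}$, Wang [W2] also matches the monodromy at infinity with ages and Lefschetz strings.

Katzarkov, Przyjalkowski and Harder [KPH] conjectured a finer symmetry; see also [Le]. Let $\mathcal X$ be a smooth Deligne–Mumford stack whose coarse space is proper over an affine variety, and let $w$ be a regular function. Put
$$
PW(\mathcal X,w)=\sum_V(ut^2)^{\operatorname{age}V}\sum_{\lambda,s,b,r}\dim\bigl(\operatorname{gr}_F^\lambda \operatorname{gr}^W_{s+b}\operatorname{gr}^P_{s+r}H^s(V,w)\bigr)\,u^\lambda t^sx^by^r .
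$$
Here $V$ runs over the coarse spaces of the inertia sectors. The filtrations $F,W,P$ are the irregular Hodge, weight and perverse Leray filtrations (§2). For $w=0$ they are the classical filtrations, and we write $PW(\mathcal X)$. For example, $PW((\mathbb C^*)^d)=(utx+y)^d$. Define
$$
(\mathcal R_df)(u,t,x,y)=(ut)^d\,f(u^{-1}t^{-2},t,y,x).
$$
On exponents this is $(\lambda,s,b,r)\mapsto(d-\lambda,\ d+s-2\lambda,\ r,\ b)$.

The *mirror P=W conjecture* [KPH, Conjecture 1.2] predicts that $PW(\check U)=\mathcal R_{\dim U}PW(U)$ for mirror log Calabi–Yau varieties of equal dimension. For toric complete intersections, [HL] proves the specialization $x=y=1$, which forgets both $W$ and $P$. I know of no earlier proof of the full identity for this class.

### New results

**Theorem A.** *Let $\Sigma,\check\Sigma$ be dual convex stacky fans. Let $w,\check w$ be nondegenerate, with Newton polytopes $\Delta_{\check\Sigma},\Delta_\Sigma$ respectively. Then*
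$$
PW(\mathcal X_{\check\Sigma},\check w)=\mathcal R_d\,PW(\mathcal X_\Sigma,w).
$$
*Both sides depend only on the two polytopes.*

Setting $x=y=1$ gives the Hodge number dualities of [HL] and [W1]. Our proof does not use those results, and it does not need quasi-projectivity.

For non-convex fans we need some terms. A conewise linear function $\psi$ on a fan with convex support is *strictly convex* if $\psi(a+a')\le\psi(a)+\psi(a')$, with equality only when $a,a'$ lie in a common cone. The fan is *quasi-projective* if such a $\psi$ exists.

Fix an integer $e\ge1$ such that, in each cone of either fan, all lattice points have coordinates in $\frac1e\mathbb Z$ with respect to the $v_\rho$. A *rescaling* of a fan is a family of pairwise coprime positive integers $\beta_\rho\equiv1\pmod e$ such that the degree function $\deg^\beta$ of the vectors $\beta_\rho v_\rho$ is strictly convex. Write $[f]_e$ for the part of $f$ whose $u$-exponents lie in $\frac1e\mathbb Z$.

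**Theorem B.** *Let $\Sigma,\check\Sigma$ be dual quasi-projective stacky fans with convex supports. Both admit rescalings. Choose any rescalings and any nonzero coefficients, and put*
$$
w_\beta=\sum_{\rho\in\check\Sigma(1)}c_\rho\chi^{\beta_\rho v_\rho},\qquad \check w_\beta=\sum_{\rho\in\Sigma(1)}\check c_\rho\chi^{\beta_\rho v_\rho}.
$$
*Then $[PW(\mathcal X_{\check\Sigma},\check w_\beta)]_e=\mathcal R_d\,[PW(\mathcal X_\Sigma,w_\beta)]_e$.*

Some condition on supports is unavoidable. The fans of $\mathbb A^2$ and $\mathbb A^2\setminus0$ are both dual to $\{0\}$ and have the same rays, so they have the same mirror.

For the third theorem, let $\Delta_0,\dots,\Delta_k$ and $\nabla_0,\dots,\nabla_k$, with $k\ge1$, be dual nef-partitions [Bo1] in dual lattices $N_0,M_0$. Put $\varphi_i(n)=-\min\langle\nabla_i,n\rangle$. We use the following standard properties, which also hold with $\Delta$ and $\nabla$ exchanged:

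* each $\Delta_i$ is a lattice polytope containing $0$;
* $\Delta_i=\{n:\varphi_j(n)\le\delta_{ij}\text{ for all }j\}$;
* $\operatorname{conv}(\bigcup\Delta_i)=\{\sum\varphi_i\le1\}$ is reflexive.

A lattice triangulation of the boundary of this reflexive polytope defines a complete toric stack. On it, $\varphi_i$ defines a globally generated line bundle $L_i$, pulled back from the coarse space. Let $\mathcal Y$ be the open substack given by the cones on which $\varphi_0=0$. Let $U\subset\mathcal Y$ be the zero locus of generic sections $f_i$ of $L_i$, for $1\le i\le k$. Define $\check U$ symmetrically. These are the mirror log Calabi–Yau complete intersections of [HL].

**Theorem C.** *For all dual nef-partitions, $PW(\check U)=\mathcal R_{\dim U}\,PW(U)$.*

When $U$ and $\check U$ are smooth varieties, for instance when the triangulations are unimodular, this is exactly the identity of [KPH]. All three theorems are equalities of dimensions; no canonical isomorphism is claimed.

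### Method

We factor the potential as $X_\Sigma\to A\to B\to\mathbb A^1$, with $A$ and $B$ affine toric varieties. The first and last maps preserve purity. So the gradings $b$ and $r$ come entirely from the middle map, which depends only on the two support cones. Its contribution is of Tate type, so Hodge numbers determine it. We prove its symmetry by induction on $d$, using one specially chosen pair of models.

## 2. Tools

We use Saito's mixed Hodge modules [Sa], including weights and the decomposition theorem. Functors are derived, and $\mathcal H^j$ denotes perverse cohomology. The module $IC_Y$ is pure of weight $\dim Y$. Put $I_Y=IC_Y[-\dim Y]$. If $Y$ has quotient singularities, then $I_Y=\mathbb Q_Y$.

### Twisted cohomology

For $\mathcal N\in MHM(\mathbb A^1)$, let $E(\mathcal N)$ be the de Rham cohomology of its exponential twist. It carries the irregular Hodge filtration $F$ and the weight filtration $E(W_\bullet\mathcal N)$. We use the following facts.

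**(E1)** The functor $E$ is exact and sends morphisms to strictly bifiltered maps. It commutes with Tate twists, kills constant modules, and sends a mixed Hodge structure supported at $0$ to its own bifiltered vector space. See [KoS, §4] and [FSY, Appendix].

Put $H^s(Y,\mathcal K,w)=E(\mathcal H^sw_*\mathcal K)$ and $H^s(Y,w)=H^s(Y,\mathbb Q_Y,w)$.

**(E2)** Let $X$ be smooth, with a smooth projective compactification $\bar X$ whose boundary $D$ has simple normal crossings. Let $D_\infty$ be the pole divisor of $w$. Suppose that, near $D_\infty$, the zero divisor of $w$ is smooth and transversal to the strata of $D$. Let $F^\lambda$ be the complex with differential $d+dw\wedge$ and terms
$$
\Omega^p_{\bar X}(\log D)\bigl(\lfloor(p-\lambda)D_\infty\rfloor\bigr),\qquad p\ge\lambda .
$$
Then $\operatorname{gr}_F^\lambda H^s(X,w)=\mathbb H^s(\bar X,F^\lambda/F^{>\lambda})$. See [Yu], [ESY] and [CY, §2].

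For an orbifold, both our filtration and the one in [HL] are induced from a resolution, since pull-back is split by trace. This remark is needed only to compare with [HL].

If $\pi:V\to A$ is proper, $A$ is affine and $w$ is a function on $A$, then $P$ is the filtration induced by the perverse truncations of $\pi_*\mathbb Q_V$. For $V$ with quotient singularities, the decomposition theorem gives
$$
\operatorname{gr}^P_{s+r}H^s(V,w)=H^{-r}(A,\mathcal H^{s+r}\pi_*\mathbb Q_V,w).\tag{1}
$$
This does not depend on $\pi$, because $\operatorname{Spec}\Gamma(V,\mathcal O)\to A$ is finite.

### Toric sheaves

For a toric variety $Y$, let $\mathcal T(Y)\subset D^bMHM(Y)$ consist of the objects whose restriction to each orbit $O$ has cohomology modules that are iterated extensions of Tate twists of $\mathbb Q_O[\dim O]$.

Call a morphism *split* if it maps each orbit onto an orbit $O$ by a projection $O\times(\text{torus})\to O$. This holds when the corresponding inclusions of character lattices are saturated. Examples are toric resolutions and inclusions of invariant open subsets or orbit closures.

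**Lemma 1.** *An object lies in $\mathcal T(Y)$ if and only if all composition factors of its cohomology modules have the form $IC_{\bar O}(k)$. For split $f$, both $f_!$ and $f_*$ preserve $\mathcal T$.*

*Proof.* The category $\mathcal T(Y)$ is triangulated, closed under summands, and generated by the extensions by zero of the $\mathbb Q_O(k)$. The compactly supported cohomology of a torus is of Tate type, so $f_!$ preserves $\mathcal T$.

Applying this to a toric resolution of $\bar O$ shows that $IC_{\bar O}\in\mathcal T(Y)$. By induction on $\dim O$, the $IC_{\bar O}(k)$ also generate $\mathcal T(Y)$. This proves the first claim. Hence $\mathcal T$ is stable under Verdier duality, which gives the claim for $f_*$. ∎

Let $K$ be a rational polyhedral cone, not necessarily pointed or full-dimensional. For faces $\tau\le\theta$, let $g_{\tau,\theta}$ and $g^*_{\tau,\theta}$ be Stanley's $g$-polynomials of the interval $[\tau,\theta]$ and of its opposite. Given a degree function on $K$, put
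$$
h_\theta(q)=(1-q)^{\dim\theta}\sum_{n\in\theta\cap N}q^{\deg n},\qquad
\ell_\theta=\sum_{\tau\le\theta}(-1)^{\dim\theta-\dim\tau}h_\tau\,g^*_{\tau,\theta}.\tag{2}
$$
By Stanley's inversion formula [St, §8], the $\ell_\theta$ are the unique solution of
$$
h_\theta=\sum_{\tau\le\theta}\ell_\tau\,g_{\tau,\theta}.\tag{3}
$$
For a cone $\check K\subset M_{\mathbb R}$ with a degree function, we write $\check h_\eta,\check\ell_\eta$.

Put
$$
A=\operatorname{Spec}\mathbb C[K^\vee\cap M],\qquad B=\operatorname{Spec}\mathbb C[\check K\cap M].
$$
A face $\theta\le K$ gives an orbit $O_\theta\subset A$, whose closure $A_\theta$ has dimension $d-\dim\theta$. A face $\eta\le\check K$ gives an orbit $O_\eta\subset B$, whose closure $B_\eta$ has dimension $\dim\eta$. In Grothendieck groups let $q=[\mathbb Q(-1)]$. We use the classical stalk formula [Fi], [DL, §6]:

**(IC)** The stalk of $I_{A_\tau}$ along $O_\theta$ has class $g_{\tau,\theta}(q)$. The stalk of $I_{B_\eta}$ along $O_\zeta$ has class $g^*_{\zeta,\eta}(q)$.

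## 3. A Koszul complex

In §§3–4, $\Sigma$ has convex support $K$. The potential $w=\sum c_m\chi^m$ is nondegenerate with Newton polytope $\check\Delta$, and $\check K=\mathbb R_{\ge0}\check\Delta$ is contained in $K^\vee$. On $\check K$ we use the degree function $\deg m=\min\{a\ge0:m\in a\check\Delta\}$.

Call $\Sigma$ *good* if it is a subfan of a smooth projective fan and its $v_\rho$ are primitive. Every rational cone is the support of a good fan: resolve the fan of a hyperplane arrangement that includes its defining hyperplanes and the coordinate hyperplanes.

For good $\Sigma$, write $\xi^n$ ($n\in K\cap N$) for the monomials of the Stanley–Reisner ring. Thus $\xi^n\xi^{n'}=\xi^{n+n'}$ if $n,n'$ lie in a common cone, and the product is zero otherwise. Set $\chi^m\xi^n=0$ when $\langle m,n\rangle>0$. The following complex is a form of Borisov's double Koszul complex [Bo2]; compare [W1].

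**Lemma 2.** *Let $\Sigma$ be good. Then $\operatorname{gr}_FH^*(X_\Sigma,w)$ is the cohomology of*
$$
\bigoplus_{\substack{m\in\check K\cap M,\ n\in K\cap N\\ \langle m,n\rangle=0}}\ \bigoplus_j\ \chi^m\xi^n\otimes\Lambda^jM_{\mathbb C},
$$
*with gradings $s=j+2\deg n$ and $\lambda=j+\deg n-\deg m$. The differential is*
$$
\sum_{\rho\in\Sigma(1)}\xi^{v_\rho}\iota_{v_\rho}+\sum_{m'}c_{m'}\chi^{m'}\,m'\wedge,
$$
*where a product $\chi^{m'}\chi^m$ is retained only if $\deg(m+m')=\deg m+1$.*

*Proof.* The function $\min\langle\check\Delta,\cdot\rangle$ vanishes on $K$. So we can refine a smooth projective fan containing $\Sigma$, without changing $\Sigma$, to a smooth projective fan on whose cones this function is linear [CLS, Theorem 11.1.9]. Let $\bar X$ be its toric variety.

Since $K$ is convex, $D=\bar X\setminus X_\Sigma$ is the union of the toric divisors whose rays are not in $K$. The divisor $D_\infty$ is nef, with polytope $\check\Delta$. Orbits in $D_\infty$ correspond to faces not containing $0$, so nondegeneracy gives the hypothesis of (E2).

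Let $\bar V(n)\subset\bar X$ be the orbit closure of the smallest cone containing $n$. Put
$$
\mathcal C^{p,i}=\bigoplus_{n\in K\cap N,\ \deg n=i}\xi^n\,\mathcal O_{\bar V(n)}\otimes\Lambda^{p-i}M_{\mathbb C},\qquad \delta=\sum_{\rho\in\Sigma(1)}\xi^{v_\rho}\iota_{v_\rho}.
$$
Identify $m$ with $d\log\chi^m$. Then $(\mathcal C^{p,\bullet},\delta)$ resolves $\Omega^p_{\bar X}(\log D)$. Indeed, on a toric chart $\mathbb A^d$ the sum of these complexes is a tensor product over the coordinates $z$:

* A ray outside $K$ contributes $\mathbb C[z]\otimes\Lambda(dz/z)$, with zero differential.
* A ray in $K$ contributes $\mathbb C[z,\xi]/(z\xi)\otimes\Lambda(dz/z)$, with $\delta(dz/z)=\xi$. Its cohomology is $\mathbb C[z]\oplus\mathbb C[z]\,dz$.

Extend $d+dw\wedge$ to $\mathcal C(*D_\infty)$, linearly in the $\xi^n$. It anticommutes with $\delta$, because the anticommutator of $\iota_{v_\rho}$ and $m\wedge$ is $\langle m,v_\rho\rangle$, and $\langle m,v_\rho\rangle\chi^m\xi^{v_\rho}=0$. Hence the double complex $\mathcal C^{p,i}(\lfloor(p-\lambda)D_\infty\rfloor)$, $p\ge\lambda$, resolves $F^\lambda$.

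Each $\bar V(n)$ meets the components of $D_\infty$ transversally, so rounding commutes with restriction to $\bar V(n)$. The round-down of a nef toric $\mathbb Q$-divisor has no higher cohomology [CLS, Theorem 9.3.5]. The global sections on $\bar V(n)$ are spanned by the $\chi^m$ with $m\in\check K\cap n^\perp$ and $\deg m\le p-\lambda$.

So $R\Gamma(F^\lambda)$ is spanned by the terms $\chi^m\xi^n\otimes\Lambda^jM_{\mathbb C}$ with $j+\deg n-\deg m\ge\lambda$. The exterior derivative raises this quantity by one, so it vanishes on the associated graded complex. Now apply (E2). ∎

Take $\Sigma=\{0\}$ and $\dim\check K=d$, so that $X_\Sigma$ is the torus $T$. Euler characteristics give
$$
\sum_{s,\lambda}(-1)^s\dim\operatorname{gr}_F^\lambda H^s(T,w)\,u^\lambda=(1-u)^d\sum_mu^{-\deg m}=(-u)^d\,\check h_{\check K}(u^{-1}).\tag{4}
$$

## 4. A formula for $PW$

The potential factors as
$$
X_\Sigma\xrightarrow{\ \pi\ }A\xrightarrow{\ \mu\ }B\xrightarrow{\ w\ }\mathbb A^1 .
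$$
The map $\pi$ is proper because $K$ is convex. The character lattice of every orbit involved is saturated in $M$, so $\pi$ and $\mu$ are split.

### The first map

The sectors of $\mathcal X_\Sigma$ are indexed by the lattice points $\gamma=\sum_{\rho\subset\sigma}a_\rho v_\rho$ with $\sigma\in\Sigma$ and $0<a_\rho<1$. The coarse space $V_\gamma$ is the orbit closure of $\sigma$, and its age is $\deg\gamma$ [BCS]. Below, fractional shifts and twists are formal. The next lemma is an orbifold form of the toric decomposition theorem of [dCMM].

**Lemma 3.** *Write $\ell_\theta=\sum_i\ell_{\theta,i}q^i$. Then*
$$
\bigoplus_\gamma\pi_*\mathbb Q_{V_\gamma}(-\deg\gamma)[-2\deg\gamma]\ \cong\ \bigoplus_{\theta\le K}\bigoplus_i I_{A_\theta}(-i)[-2i]^{\oplus\ell_{\theta,i}} .
$$

*Proof.* Each $\pi_*\mathbb Q_{V_\gamma}$ is pure of weight $0$ and lies in $\mathcal T(A)$. It is therefore a sum of objects $I_{A_\theta}(-i)[-2i]$. By (IC) and (3), it remains to show that the stalk of the left side along $O_\theta$ has class $h_\theta$.

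Let $\Sigma^\circ_\theta$ be the set of cones whose relative interior lies in that of $\theta$. The fibre of $\pi$ over a point of $O_\theta$ is a disjoint union of tori of dimension $\dim\theta-\dim\sigma$, one for each $\sigma\in\Sigma_\theta^\circ$. Such a torus lies in $V_\gamma$ exactly when $\gamma\in\sigma$. So the stalk has class
$$
\sum_{\sigma\in\Sigma^\circ_\theta}(q-1)^{\dim\theta-\dim\sigma}\sum_{\gamma\in\sigma}q^{\deg\gamma}
=(1-q)^{\dim\theta}\sum_{\sigma\in\Sigma_\theta^\circ}(-1)^{\dim\theta-\dim\sigma}\sum_{n\in\sigma\cap N}q^{\deg n}.
$$
For $n\in\theta$, the sum of $(-1)^{\dim\sigma}$ over the $\sigma\in\Sigma_\theta^\circ$ containing $n$ equals $(-1)^{\dim\theta}$. Indeed, it is the compactly supported Euler characteristic of the intersection of $\operatorname{relint}\theta$ with a small open ball around $n$. The class is therefore $h_\theta$. ∎

### The last map

The next lemma follows the approach of Denef and Loeser [DL] to exponential sums.

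**Lemma 4.** *The space $H^j(B,IC_{B_\eta},w)$ vanishes for $j\ne0$. For $j=0$ it is pure of weight $\dim\eta$, and*
$$
\sum_\lambda\dim\operatorname{gr}_F^\lambda H^0(B,IC_{B_\eta},w)\,u^\lambda=u^{\dim\eta}\,\check\ell_\eta(u^{-1}).
$$

*Proof.* Put $\mathcal M=IC_{B_\eta}$. We first show that the cone of $w_!\mathcal M\to w_*\mathcal M$ is constant. This is a statement about the underlying constructible complexes.

Let $\bar B$ be the projective toric variety of $\check\Delta$. The polynomials $w$ and $1$ define sections $s_w,s_1$ of its ample bundle, and $B=\{s_1\ne0\}$. Let $\mathcal G$ be the direct image of $\mathcal M$ under $B\subset\bar B$. It is constructible for the orbit stratification, which is a Whitney stratification. Put
$$
\Gamma=\{s_w=z\,s_1\}\subset\bar B\times\mathbb A^1_z,\qquad Z=\{s_w=s_1=0\}\subset\bar B .
$$
The graph of $w$ is an open embedding $\jmath:B\to\Gamma$ with complement $Z\times\mathbb A^1$. The projection $\Gamma\to\mathbb A^1$ is proper. Let $\kappa:\Gamma\to\bar B$ be the other projection.

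The hypersurface $\Gamma$ is transversal to every stratum $O\times\mathbb A^1$. For $O\subset B$ this holds because $\Gamma$ is a graph there. For the other orbits it is nondegeneracy. Hence $\kappa^*\mathcal G\cong\kappa^!\mathcal G$ [KaS, Proposition 5.4.13], and $\kappa^!\mathcal G=\jmath_*\mathcal M$ by base change.

So $\jmath_*\mathcal M$ restricts to $\mathcal G|_Z\boxtimes\mathbb Q$ on $Z\times\mathbb A^1$. The cone of $w_!\mathcal M\to w_*\mathcal M$ is thus the constant complex with fibre $R\Gamma(Z,\mathcal G)$.

By (E1), $E(\mathcal H^jw_!\mathcal M)\cong E(\mathcal H^jw_*\mathcal M)$. Since $w$ is affine, Artin vanishing kills the left side for $j<0$ and the right side for $j>0$. For $j=0$ the left side has weights $\le\dim\eta$ and the right side has weights $\ge\dim\eta$. This proves vanishing and purity.

Let $j_\zeta:O_\zeta\to B$ be the inclusion. By (IC), $[I_{B_\eta}]=\sum_{\zeta\le\eta}g^*_{\zeta,\eta}(q)[j_{\zeta!}\mathbb Q]$. Verdier duality turns this into
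$$
q^{-\dim\eta}[I_{B_\eta}]=\sum_{\zeta\le\eta}g^*_{\zeta,\eta}(q^{-1})\,q^{-\dim\zeta}\,[j_{\zeta*}\mathbb Q].
$$
The restriction $w|_{O_\zeta}$ is nondegenerate, with full-dimensional Newton polytope $\check\Delta\cap\zeta$. So (4) applies to it. Using (2), we find that the alternating Hodge polynomial of $H^*(B,I_{B_\eta},w)$ is $(-u)^{\dim\eta}\check\ell_\eta(u^{-1})$. This cohomology lies in degree $\dim\eta$ only, and the formula follows. ∎

### The middle map

By Lemma 1, the composition factors of $\mathcal H^{-r}\mu_*IC_{A_\theta}$ have the form $IC_{B_\eta}(-k)$. Only faces $\eta\perp\theta$ occur, because $\mu(A_\theta)\subset B_{\check K\cap\theta^\perp}$. For $\theta\perp\eta$ put $c=d-\dim\theta-\dim\eta$, and record the multiplicities in the Laurent polynomial
$$
J_{\theta,\eta}(x,y)=\sum_{r,k}\bigl[\mathcal H^{-r}\mu_*IC_{A_\theta}:IC_{B_\eta}(-k)\bigr]\,x^{2k+r-c}\,y^r .
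$$
It depends on the cones and their faces, but not on $\Sigma$ or $w$. Put $\tilde x=u^{1/2}x$ and $\tilde y=u^{-1/2}t^{-1}y$.

**Proposition 5.** *For every stacky fan $\Sigma$ with convex support $K$,*
$$
PW(\mathcal X_\Sigma,w)=\sum_{\theta\perp\eta}\ell_\theta(ut^2)\,\check\ell_\eta(u^{-1})\,(ut)^{\dim\eta}\,(u^{1/2}t)^{c}\,J_{\theta,\eta}(\tilde x,\tilde y).\tag{5}
$$

*Proof.* By (1), a summand $I_{A_\theta}(-i)[-2i]$ in Lemma 3 contributes $H^{-r}(A,IC_{A_\theta},w)(-i)$ to the coefficient of $y^r$. It does so in degree $s=2i+d-\dim\theta-r$.

By Lemmas 1 and 4, every module in $\mathcal T(B)$ has twisted cohomology only in degree $0$. So $H^0(B,-,w)$ is exact on these modules, and
$$
H^{-r}(A,IC_{A_\theta},w)=H^0(B,\mathcal H^{-r}\mu_*IC_{A_\theta},w).
$$
By (E1), its graded dimensions are sums over composition factors.

By Lemma 4, a factor $IC_{B_\eta}(-k)$ contributes a pure piece of weight $2i+2k+\dim\eta$, with Hodge polynomial $u^{i+k+\dim\eta}\check\ell_\eta(u^{-1})$. Its weight minus $s$ is $b=2k+r-c$. Substituting $k=(c+b-r)/2$ and $s=2i+\dim\eta+c-r$ gives (5). ∎

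If $\check K=K^\vee$, then $\mu$ is the identity, and (5) has the shape of the Borisov–Mavlyutov formula [BM].

## 5. The symmetry

Let $\Sigma,\check\Sigma$ be dual stacky fans with convex supports $K,\check K$. Let $\Phi$ be the right side of (5), with $\ell$ and $\check\ell$ computed from the degree functions of the two fans. Define $\check J_{\eta,\theta}$ and $\check\Phi$ by exchanging the two sides.

The substitution in $\mathcal R_d$ exchanges $ut^2$ with $u^{-1}$, and $\tilde x$ with $\tilde y$. It sends $ut$ to $(ut)^{-1}$ and $u^{1/2}t$ to $u^{-1/2}$. Therefore
$$
\check\Phi-\mathcal R_d\Phi=\sum_{\theta\perp\eta}\check\ell_\eta(ut^2)\,\ell_\theta(u^{-1})\,(ut)^{\dim\theta}(u^{1/2}t)^c\,\bigl(\check J_{\eta,\theta}(\tilde x,\tilde y)-J_{\theta,\eta}(\tilde y,\tilde x)\bigr).\tag{6}
$$

We first realize $\Phi$ geometrically. The idea of rescaling rays and keeping an integrally graded part comes from [HL].

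**Lemma 6.** *If $\check\Sigma$ is quasi-projective, it has a rescaling. For any rescaling:*

1. *$w_\beta$ is nondegenerate, with Newton polytope $\{\deg^\beta\le1\}$.*
2. *The conewise linear map $m=\sum a_\rho v_\rho\mapsto\beta m=\sum a_\rho\beta_\rho v_\rho$ is a bijection from $\check K\cap M$ onto the set of lattice points with $\deg^\beta\in\frac1e\mathbb Z$. It preserves each cone, and $\deg^\beta(\beta m)=\deg m$.*
3. *$[PW(\mathcal X_\Sigma,w_\beta)]_e=\Phi$.*

*Proof.* Let $\psi$ be strictly convex. Its epigraph contains no line, so after adding a linear function we may assume $\psi>0$ away from $0$. Strict convexity is an open, scale-invariant condition on the numbers $\psi(v_\rho)$. By the prime number theorem for arithmetic progressions, there are distinct primes $\beta_\rho\equiv1\pmod e$ with $\beta_\rho\sim L/\psi(v_\rho)$ as $L\to\infty$. For large $L$ they form a rescaling.

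(1) By strict convexity, the faces of $\{\deg^\beta\le1\}$ not containing $0$ are the simplices $\operatorname{conv}(\beta_\rho v_\rho:\rho\subset\sigma)$. The exponents on such a face are linearly independent, so the truncation has no critical point.

(2) Since $ea_\rho\in\mathbb Z$ and $\beta_\rho\equiv1\pmod e$, we have $\beta m-m\in M$. Conversely, let $m'=\sum a'_\rho v_\rho$ be a lattice point with $\sum a'_\rho/\beta_\rho\in\frac1e\mathbb Z$. Pairwise coprimality forces $\beta_\rho\mid ea'_\rho$. So $a_\rho=a'_\rho/\beta_\rho$ lies in $\frac1e\mathbb Z$, and $a_\rho'-a_\rho\in\mathbb Z$. Hence $m=\sum a_\rho v_\rho$ is a lattice point with $\beta m=m'$.

(3) Apply (5) to $w_\beta$. All factors other than $\check\ell_\eta$ together have $u$-exponents in $\frac1e\mathbb Z$. By part (2), taking the $\frac1e\mathbb Z$-part turns the polynomials $\check h_\eta$ of $\deg^\beta$ into those of $\deg$. The same then holds for the $\check\ell_\eta$. ∎

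**Theorem 7.** *For all rational cones $K,\check K$ with $\langle\check K,K\rangle\ge0$, and all faces $\theta\perp\eta$,*
$$
\check J_{\eta,\theta}(x,y)=J_{\theta,\eta}(y,x).
$$

When one cone is $\{0\}$, this relates the weights of the direct image from a torus to the intersection cohomology of the dual toric variety. That case is known from toric Koszul duality [BL] and from [RW].

*Proof.* We use induction on $d$. For $d=0$ both sides equal $1$.

**Step 1: the case $(\theta,\eta)\ne(0,0)$.** The lattices
$$
N'=(N\cap\eta^\perp)/(N\cap\mathbb R\theta),\qquad M'=(M\cap\theta^\perp)/(M\cap\mathbb R\eta)
$$
are dual, of rank $c<d$. Let $K'$ and $\check K'$ be the images of $K\cap\eta^\perp$ and $\check K\cap\theta^\perp$. Both are pointed. Let $\mu':A'\to B'$ and $J'$ be attached to this pair of cones.

The map $A_\theta\to B_{\check K\cap\theta^\perp}$ comes from the inclusion $\check K\cap\theta^\perp\subset K^\vee\cap\theta^\perp$. The multiplicity of $IC_{B_\eta}(-k)$ can be computed after inverting a monomial in the relative interior of $\eta$. This adds $\mathbb R\eta$ to both cones.

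Modulo $\mathbb R\eta$, the first cone becomes $\check K'$. The second becomes $K'^\vee$, because
$$
\bigl((K^\vee\cap\theta^\perp)+\mathbb R\eta\bigr)^\vee=(K+\mathbb R\theta)\cap\eta^\perp=(K\cap\eta^\perp)+\mathbb R\theta .
$$
A splitting $M\cap\theta^\perp\cong(M\cap\mathbb R\eta)\oplus M'$ therefore identifies the localized map with $\mathrm{id}_{O_\eta}\times\mu'$. External product with $IC_{O_\eta}$ is exact and preserves intersection complexes. Hence $J_{\theta,\eta}=J'_{0,0}$.

The construction is symmetric, so also $\check J_{\eta,\theta}=\check J'_{0,0}$. The induction hypothesis applies.

**Step 2: a symmetric pair of models.** It remains to treat $\theta=\eta=0$, so both cones are pointed. Choose good fans $\Sigma,\check\Sigma$ with supports $K,\check K$. Take $e=1$, choose rescalings, and take the coefficients of both potentials to be $1/\beta_\rho$.

Consider the part of the complex of Lemma 2 for $(X_\Sigma,w_\beta)$ with $\lambda\in\mathbb Z$. By Lemma 6(2), it involves exactly the monomials $\check\xi^m:=\chi^{\beta m}$. By strict convexity, they multiply as in the Stanley–Reisner ring of $\check\Sigma$. Also $\langle\beta m,n\rangle=0$ if and only if $\langle m,n\rangle=0$. So this part is
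$$
\bigoplus_{\langle m,n\rangle=0}\check\xi^m\xi^n\otimes\Lambda^\bullet M_{\mathbb C},\quad\text{with differential}\quad\sum_{\rho\in\Sigma(1)}\xi^{v_\rho}\iota_{v_\rho}+\sum_{\rho\in\check\Sigma(1)}\check\xi^{v_\rho}\,v_\rho\wedge .
$$

Fix a nonzero $\Omega\in\Lambda^dN_{\mathbb C}$. The map $m_1\wedge\dots\wedge m_j\mapsto\iota_{m_1}\cdots\iota_{m_j}\Omega$ is an isomorphism $\Lambda^jM_{\mathbb C}\to\Lambda^{d-j}N_{\mathbb C}$. It turns $m\wedge$ into $\iota_m$ and $\iota_n$ into $n\wedge$. So it identifies this complex with the corresponding complex for $(X_{\check\Sigma},\check w_\beta)$.

It sends $(j,\deg n,\deg m)$ to $(d-j,\deg m,\deg n)$, hence $(\lambda,s)$ to $(d-\lambda,d+s-2\lambda)$. By Lemma 6(3), this says that $\check\Phi-\mathcal R_d\Phi$ vanishes at $x=y=1$.

**Step 3.** By Step 1, only the term $\theta=\eta=0$ survives in (6). For that term $\ell_0=\check\ell_0=1$. So Step 2 gives
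$$
\check J_{0,0}(u^{1/2},\,u^{-1/2}t^{-1})=J_{0,0}(u^{-1/2}t^{-1},\,u^{1/2}).
$$
The monomials $u^{1/2}$ and $u^{-1/2}t^{-1}$ are algebraically independent. Hence $\check J_{0,0}(x,y)=J_{0,0}(y,x)$. ∎

**Proof of Theorems A and B.** By Theorem 7 and (6), $\check\Phi=\mathcal R_d\Phi$ for all dual stacky fans with convex supports.

If the fans are convex, their degree functions are those of the polytopes $\Delta_\Sigma$ and $\Delta_{\check\Sigma}$. Proposition 5 then gives $PW(\mathcal X_\Sigma,w)=\Phi$ and $PW(\mathcal X_{\check\Sigma},\check w)=\check\Phi$, and these depend only on the polytopes. This proves Theorem A. Theorem B follows from Lemma 6(3), applied to both sides. ∎

## 6. Log Calabi–Yau complete intersections

We use the Cayley trick, as in [Cl] and [HL]. The additional point is that it respects the perverse filtration.

Let $\mathcal V$ be the total space of $\bigoplus_{i=1}^kL_i^{-1}$ over $\mathcal Y$. Let $w$ be the fibrewise linear function defined by $(f_1,\dots,f_k)$.

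The fan of $\mathcal V$ lies in $N_0\oplus\mathbb Z^k$. Write $\epsilon_i$ for the standard basis of $\mathbb Z^k$. The ray vectors are $(0,\epsilon_i)$ and $(v,\epsilon_i)$, where $v\in\Delta_i$ is a vertex of the triangulation and $1\le i\le k$. The support is
$$
\{(n,a):\varphi_0(n)=0,\ a_i\ge\varphi_i(n)\text{ for }1\le i\le k\}.
$$
It is convex because the $\varphi_i$ are convex and nonnegative. The degree function $\sum a_i$ is linear. So the fan is convex, with polytope $\operatorname{conv}(0,\Delta_1\times\epsilon_1,\dots,\Delta_k\times\epsilon_k)$.

The function $w$ is nondegenerate, with Newton polytope $\operatorname{conv}(0,\nabla_1\times\epsilon_1^*,\dots,\nabla_k\times\epsilon_k^*)$. Since $\langle\nabla_j,\Delta_i\rangle+\delta_{ij}\ge0$, Theorem A applies to $(\mathcal V,w)$ and its counterpart $(\check{\mathcal V},\check w)$, with $d=\dim U+2k$.

We have $\mathcal R_d\bigl((ut^2)^kf\bigr)=(ut^2)^k\,\mathcal R_{d-2k}f$. So Theorem C follows from the next proposition.

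**Proposition 8.** $PW(\mathcal V,w)=(ut^2)^k\,PW(U)$.

*Proof.* Isotropy groups act trivially on the $L_i$. So a sector $Y$ of $\mathcal Y$ gives a sector $V$ of $\mathcal V$, which is a vector bundle over $Y$. It also gives a union of sectors $Z=Y\cap\{f_1=\dots=f_k=0\}$ of $U$. All of these have the same age, and every sector arises in this way. By Bertini's theorem, $Z$ is empty or has pure codimension $k$ and quotient singularities. We prove the identity for each pair $(V,Z)$.

Let $A$ and $S$ be the affinizations of $\mathcal V$ and $\mathcal Y$, and let $\alpha:A\to S$ be the induced map. The maps $\pi:V\to A$ and $\pi^Z:Z\to S$ are proper. Let $j$ be the inclusion of $A\setminus w^{-1}(1)$, and put
$$
\Theta=\alpha_*j_!j^* .
$$
This functor is right t-exact, because $j$ is an affine open embedding and $\alpha$ is affine.

As in Lemma 3, write $\pi_*\mathbb Q_V[\dim V]=\bigoplus_l\mathcal M_l[-l]$, where each $\mathcal M_l$ is a sum of Tate twists of the $IC_{A_\theta}$. By Verdier duality, $\mathcal M_l$ and $\mathcal M_{-l}$ have isomorphic underlying perverse sheaves.

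*Each $\Theta\mathcal M_l$ is perverse.* The locus $\{w=1\}\subset V$ is an affine-space bundle over $Y\setminus Z$. Let $i:Z\to Y$ be the inclusion. The direct image on $Y$ of the complex of the pair $(V,\{w=1\})$ is therefore $i_*i^!\mathbb Q_Y$. This equals $i_*\mathbb Q_Z(-k)[-2k]$, since $Y$ and $Z$ are rational homology manifolds. By proper base change for $\pi$,
$$
\bigoplus_l\Theta\mathcal M_l[-l]\cong\pi^Z_*\mathbb Q_Z[\dim Z](-k).\tag{7}
$$

Let $a_{l,p}$ be the length of the perverse sheaf $\mathcal H^p\Theta\mathcal M_l$. Then $a_{l,p}=a_{-l,p}$, and $a_{l,p}=0$ for $p>0$. The complex underlying the right side of (7) is self-dual, so $\sum(l+p)a_{l,p}=0$. Hence $\sum p\,a_{l,p}=0$, which forces $a_{l,p}=0$ for $p\ne0$. It follows that
$$
\Theta\mathcal M_l\cong\mathcal H^l\bigl(\pi^Z_*\mathbb Q_Z[\dim Z]\bigr)(-k).\tag{8}
$$

*The spaces $H^p(S,\Theta\mathcal M_l)$ and $H^p(A,\mathcal M_l,w)$ have the same $(F,W)$-graded dimensions.* The function $w$ has weight one for fibrewise scaling, which is a one-parameter subgroup of the torus. So $(A,\mathcal M_l)$ is a product over $\mathbb G_m\subset\mathbb A^1$.

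Put $\mathcal N=w_*\mathcal M_l$, and let $j'$ be the inclusion of $\mathbb A^1\setminus\{1\}$. The product structure has two consequences. First, every composition factor of $\mathcal H^p\mathcal N$ is constant or supported at $0$. Second, $w_*j_!j^*\mathcal M_l=j'_!j'^*\mathcal N$, so that
$$
H^p(S,\Theta\mathcal M_l)=H^p(\mathbb A^1,j'_!j'^*\mathcal N).
$$
The functor $R\Gamma(\mathbb A^1,j'_!j'^*-)$ kills constant modules. It sends a Hodge structure supported at $0$ to itself, in degree $0$. By (E1), the same is true of $E$. So the graded dimensions of both spaces are those of the sum of the composition factors of $\mathcal H^p\mathcal N$ supported at $0$.

Now combine this with (1) and (8). The pieces of $H^s(V,w)$ and of $H^{s-2k}(Z)(-k)$ with the same index $r$ have the same $(F,W)$-graded dimensions. The shift and twist leave $b$ unchanged and multiply the generating polynomial by $(ut^2)^k$. ∎

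**Example.** Take $\mathbb P^3$ with $L_0=\mathcal O(1)$ and $L_1=\mathcal O(3)$. Then $U$ is an affine cubic surface, and
$$
PW(U)=y^2+6ut^2+(u+u^2)t^2x .
$$
Theorem C gives
$$
PW(\check U)=u^2t^2x^2+6ut^2+(1+ut^2)y .
$$
The two weight-three classes of $U$, which come from the elliptic curve at infinity, correspond to the two classes of $\check U$ with $r=1$.

## References

[BB] V. Batyrev, L. Borisov, *Mirror duality and string-theoretic Hodge numbers*, Invent. Math. 126 (1996).

[BCS] L. Borisov, L. Chen, G. Smith, *The orbifold Chow ring of toric Deligne–Mumford stacks*, J. Amer. Math. Soc. 18 (2005).

[BL] T. Braden, V. Lunts, *Equivariant-constructible Koszul duality for dual toric varieties*, Adv. Math. 201 (2006).

[BM] L. Borisov, A. Mavlyutov, *String cohomology of Calabi–Yau hypersurfaces via mirror symmetry*, Adv. Math. 180 (2003).

[Bo1] L. Borisov, *Towards the mirror symmetry for Calabi–Yau complete intersections in Gorenstein toric Fano varieties*, arXiv:alg-geom/9310001.

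[Bo2] L. Borisov, *On stringy cohomology spaces*, Duke Math. J. 163 (2014).

[Cl] P. Clarke, *Dual fans and mirror symmetry*, arXiv:1501.04713.

[CLS] D. Cox, J. Little, H. Schenck, *Toric Varieties*, AMS, 2011.

[CY] K.-C. Chen, J.-D. Yu, *The Künneth formula for the twisted de Rham and Higgs cohomologies*, SIGMA 14 (2018), 055.

[dCMM] M. de Cataldo, L. Migliorini, M. Mustață, *Combinatorics and topology of proper toric maps*, J. reine angew. Math. 744 (2018).

[DL] J. Denef, F. Loeser, *Weights of exponential sums, intersection cohomology, and Newton polyhedra*, Invent. Math. 106 (1991).

[ESY] H. Esnault, C. Sabbah, J.-D. Yu, *$E_1$-degeneration of the irregular Hodge filtration*, J. reine angew. Math. 729 (2017).

[Fi] K.-H. Fieseler, *Rational intersection cohomology of projective toric varieties*, J. reine angew. Math. 413 (1991).

[FSY] J. Fresán, C. Sabbah, J.-D. Yu, *Hodge theory of Kloosterman connections*, Duke Math. J. 171 (2022).

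[HL] A. Harder, S. Lee, *Irregular Hodge numbers of stacky Clarke mirror pairs*, arXiv:2408.09016.

[KaS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[KoS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, Commun. Number Theory Phys. 5 (2011).

[KPH] L. Katzarkov, V. Przyjalkowski, A. Harder, *P=W phenomena*, arXiv:1905.08706.

[Le] S. Lee, *Mirror P=W conjecture and extended Fano/Landau–Ginzburg correspondence*, Adv. Math. (2024).

[RW] T. Reichelt, U. Walther, *Weight filtrations on GKZ-systems*, arXiv:1809.04247.

[Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).

[St] R. Stanley, *Subdivisions and local $h$-vectors*, J. Amer. Math. Soc. 5 (1992).

[W1] H. Wang, *Stringy irregular Hodge numbers for non-simplicial toric Landau–Ginzburg data*, arXiv:2609.29579.

[W2] H. Wang, *Motivic vanishing cycles at infinity and toric Landau–Ginzburg mirror symmetry*, arXiv:2610.00289.

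[Yu] J.-D. Yu, *Irregular Hodge filtration on twisted de Rham cohomology*, Manuscripta Math. 144 (2014).
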